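# The anisotropic elastic Calderón problem: generic uniqueness and analytic counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions $n\ge3$, local static boundary measurements determine the boundary Taylor series of a generic, fully anisotropic elasticity tensor. They therefore determine generic analytic and piecewise analytic tensors throughout the body. Dynamic measurements of arbitrarily short duration also determine an analytic density. Genericity cannot be removed: in a ball in $\mathbb R^3$, there are families of analytic tensors, of arbitrarily large dimension, with the same Dirichlet-to-Neumann map.

## 1. Introduction

Let $\mathcal C$ be the cone of positive definite symmetric bilinear forms on real symmetric $n\times n$ matrices. For $n=3$ it has dimension 21. Let $\Omega\subset\mathbb R^n$ be a bounded connected smooth domain with inward unit normal $\nu$. For a bounded, uniformly positive field $C:\Omega\to\mathcal C$, put
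$$L_Cu=-\operatorname{div}(C\varepsilon(u)),\qquad \varepsilon(u)=\tfrac12(\nabla u+\nabla u^T).$$
The Dirichlet-to-Neumann (DN) map $\Lambda_C$ sends the boundary value of a solution of $L_Cu=0$ to its outward traction. For an open set $\Sigma\subset\partial\Omega$, the local map $\Lambda_C^\Sigma$ has inputs supported in $\Sigma$ and outputs restricted to $\Sigma$.

The anisotropic elastic Calderón problem asks whether these data determine $C$. The diffeomorphism obstruction known for conductivities does not transfer, because changes of variables generally destroy the symmetries of $C$.

### Previous results

**Isotropic media.** Boundary determination is due to Nakamura and Uhlmann [NU1]. Tan and Liu [TL] obtained it on Riemannian manifolds, together with analytic uniqueness. Smooth uniqueness in $\mathbb R^3$ is established in the 2026 preprints [O, DD].

**Static anisotropic media.** The paper [NU1] also treats a planar anisotropic case. Transversely isotropic media with known axis are studied at the boundary in [NTU] and by linearization in [YZ]. Without material symmetry, the best three-dimensional result I know is that of Cârstea, Honda and Nakamura [CHN]. They prove uniqueness for piecewise *constant* tensors with *curved* interfaces.

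Yang and Zhai [YZ] describe nonuniqueness for general tensors as "widely believed". There is an earlier nonuniqueness theorem of Nakamura and Tanuma [NT]. To my knowledge it concerns planar media, although I have not been able to consult it.

**Dynamic anisotropic media.** De Hoop, Nakamura and Zhai [HNZ] treat piecewise analytic transversely isotropic and orthorhombic media. Ilmavirta, Salo, Schlüter and Windisch [ISSW] recently determined the boundary *values* of the tensor and density for generic pairs of media. They leave the normal derivatives open. They also record the conjecture that the dynamic DN map determines generic media in the interior.

### New results

Write $a\odot b=\frac12(a\otimes b+b\otimes a)$. The acoustic matrix is defined by
$$b\cdot\Gamma_C(\zeta)a=C(a\odot\zeta,b\odot\zeta),$$
with all products extended complex bilinearly.

For constant $C$, the DN map of the half-space $x\cdot\nu>0$ is a Fourier multiplier $Z_{C,\nu}(\xi)$, $\xi\in\nu^\perp\setminus0$. This positive definite Hermitian matrix is the surface impedance tensor [T].

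**Definition.** The pair $(C,\nu)$ is *rigid* if $C$ is the only element $C'\in\mathcal C$ with $Z_{C',\nu}=Z_{C,\nu}$.

Throughout, $n\ge3$.

**Theorem 1 (rigidity is generic).**

(a) If the polynomial $\det\Gamma_C$ has no repeated factor, then $(C,\nu)$ is rigid for all $\nu$ outside a proper real-analytic subset of $S^{n-1}$.

(b) For every $\nu$, the pair $(C,\nu)$ is rigid for all $C$ outside a proper real-analytic subset of $\mathcal C$.

In particular, rigidity holds on an open dense set of full measure. Below it is assumed for only one of the two media.

**Theorem 2 (boundary determination).** Let $C_1,C_2\in C^\infty(\overline\Omega;\mathcal C)$, and let $(C_1(x_0),\nu(x_0))$ be rigid at some $x_0\in\partial\Omega$. If $\Lambda_{C_1}-\Lambda_{C_2}$ is smoothing near $x_0$, then $C_1-C_2$ vanishes to infinite order on a boundary neighbourhood of $x_0$.

Rigidity is the sharp hypothesis here. If it fails, two different constant tensors have the same full DN symbol on a flat boundary patch.

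For the next theorem, let $D_1,\dots,D_N$ be disjoint connected open sets covering $\Omega$ up to a null set. Assume there are points $x_k\in\partial D_k$ such that:

- $x_1\in\Sigma$, and $\Omega$ coincides with $D_1$ near $x_1$;
- for $k\ge2$, a smooth hypersurface $S_k$ through $x_k\in\Omega$ divides a neighbourhood of $x_k$ into a part of $D_k$ and a part of some $D_l$ with $l<k$.

Let $\nu_k$ be the unit normal at $x_k$ pointing into $D_k$. Flat interfaces are allowed, and so is $N=1$.

**Theorem 3 (global uniqueness).** Suppose each $C_j|_{D_k}$, $j=1,2$, extends to an analytic $\mathcal C$-valued function near $\overline{D_k}$. Suppose each $(C_1|_{D_k}(x_k),\nu_k)$ is rigid. If $\Lambda^\Sigma_{C_1}=\Lambda^\Sigma_{C_2}$, then $C_1=C_2$.

The local dynamic DN map is defined in the same way for $\rho\,\partial_\tau^2u+L_Cu=0$, with zero initial data.

**Theorem 4 (dynamic data).** Let $C_j$ and $\rho_j>0$ be smooth on $\overline\Omega$, and let $(C_1(x_0),\nu(x_0))$ be rigid at some $x_0\in\Sigma$. Suppose the dynamic DN maps agree on $\Sigma\times(0,\tau_0)$ for some $\tau_0>0$. Then $C_1-C_2$ and $\rho_1-\rho_2$ vanish to infinite order on the boundary near $x_0$. If the coefficients are analytic on $\overline\Omega$, they agree everywhere.

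For $n\ge3$, this answers the question on derivatives in [ISSW] and proves the analytic case of the conjecture recorded there. The smooth case of that conjecture is not addressed.

**Theorem 5 (nonuniqueness).** Let $n=3$ and $d\ge1$.

(a) Arbitrarily close to any constant isotropic tensor in $\mathcal C$, there is a $d$-parameter family of distinct $\mathcal C$-valued fields, analytic on the closed unit ball, with the same full static DN map.

(b) In every $\Omega$ there is a $d$-parameter family of distinct smooth $\mathcal C$-valued fields with the same full static DN map. They can be chosen to equal any prescribed smooth field near $\partial\Omega$.

Thus neither rigidity nor analyticity can be dropped from Theorem 3.

### Method

The starting point is the idea of [TL], which goes back to [LU]. The DN map solves a matrix Riccati equation, whose symbol reveals one normal derivative of the coefficients at a time. In [TL] the principal equation is solved explicitly, which is not available for general anisotropy. We show instead that the fibres of $C\mapsto Z_{C,\nu}$ are affine in suitable coordinates, and then that they are generically points. The counterexamples come from an exact finite-dimensional reduction of the same Riccati equation in a ball.

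## 2. The impedance tensor: proof of Theorem 1

### 2.1. Affine coordinates

Fix $\nu$. Every symmetric matrix is uniquely $e+\nu\odot v$, with $e\in\operatorname{Sym}^2(\nu^\perp)$ and $v\in\mathbb R^n$. Completing the square gives
$$C(e+\nu\odot v,\;e+\nu\odot v)=G(e,e)+(v+Fe)\cdot S^{-1}(v+Fe).$$
Here $G$ and $S$ are positive definite, and $F$ is an arbitrary linear map. Thus $m(C)=(G,F,S)$ is an analytic diffeomorphism of $\mathcal C$ onto an open convex set. These are the variables of Backus averaging [B].

We use the Stroh formalism [T]. For $\xi\in\nu^\perp$, let
$$T=\Gamma_C(\nu)=S^{-1},\qquad Q=\Gamma_C(\xi),\qquad b\cdot Ra=C(b\odot\nu,a\odot\xi).$$
Put $t=x\cdot\nu$, $D=-i\partial_t$ and $s=TDu+Ru$. The field $e^{ix\cdot\xi}u(t)$ is a solution exactly when $D(u,s)=N(\xi)(u,s)$, where
$$N=\begin{pmatrix}-E&S\\-M&-E^T\end{pmatrix},\qquad E=SR,\quad M=Q-R^TSR.$$
The eigenvalues of $N$ are the roots $\tau$ of $\det\Gamma_C(\xi+\tau\nu)$. The eigenvectors are $(a,(R+\tau T)a)$ with $\Gamma_C(\xi+\tau\nu)a=0$.

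For real $\xi\ne0$, no eigenvalue is real. The spectral subspace for the upper half-plane consists of the Cauchy data of decaying solutions:
$$\mathcal E_+(\xi)=\{(a,iZ_{C,\nu}(\xi)a):a\in\mathbb C^n\}.$$
By the Riesz projection formula, $Z$ is analytic in $(C,\nu,\xi)$.

Set $e_\xi u=\xi\odot(u-(u\cdot\nu)\nu)$. Since $\xi\odot u=e_\xi u+(u\cdot\nu)\,\nu\odot\xi$, we obtain
$$E=\xi\nu^T+Fe_\xi,\qquad M=e_\xi^TGe_\xi .$$
Hence $N$ is an *affine* function of $m$. An increment $h=(G',F',S')$ changes $N$ by
$$K_h(\xi)=\begin{pmatrix}-F'e_\xi&S'\\-M'&-(F'e_\xi)^T\end{pmatrix},\qquad M'=e_\xi^TG'e_\xi .$$
Define the vector space
$$\mathcal K=\{h:\ K_h(\xi)\mathcal E_+(\xi)\subset\mathcal E_+(\xi)\text{ for all }\xi\in\nu^\perp\setminus0\}.$$

**Lemma 6.** The following are equivalent:

1. $(C,\nu)$ is rigid;
2. $\mathcal K=0$;
3. the differential $dZ$ of $C'\mapsto Z_{C',\nu}$ at $C$ is injective.

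*Proof.* Let $h=m(C')-m(C)$. If $Z_{C',\nu}=Z_{C,\nu}$, then both $N$ and $N+K_h$ preserve $\mathcal E_+$, so $h\in\mathcal K$.

Conversely, let $h\in\mathcal K$. The matrices $N+\theta K_h$, $0\le\theta\le1$, preserve $\mathcal E_+$. By convexity they come from elements of $\mathcal C$, so they have no real eigenvalues. Their $n$ eigenvalues on $\mathcal E_+$ therefore stay in the upper half-plane. Thus $\mathcal E_+$ remains the upper spectral subspace, and $Z_{C',\nu}=Z_{C,\nu}$.

This proves that 1 and 2 are equivalent and that $\mathcal K\subset\ker dZ$. For the reverse inclusion, write $N\binom{I}{iZ}=\binom{I}{iZ}X$ and differentiate in a direction $h\in\ker dZ$. The result is $K_h\binom{I}{iZ}=\binom{I}{iZ}dX[h]$, so $h\in\mathcal K$. ∎

Let $\Delta(C,\nu)$ be the determinant of the quadratic form
$$H\longmapsto\int_{\xi\in\nu^\perp,\ |\xi|=1}|dZ[H](\xi)|^2$$
on the space of elasticity tensors. The function $\Delta$ is real analytic, and by Lemma 6 rigidity is equivalent to $\Delta\ne0$. In particular, rigidity is an open condition.

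### 2.2. Commuting increments vanish

**Lemma 7.** If $[N(\xi),K_h(\xi)]=0$ for all $\xi\in\nu^\perp$, then $h=0$.

*Proof.* Since $e_\xi\nu=0$, we have $K_h(\nu,0)=0$ and $N(\nu,0)=(-\xi,0)$. Commutation gives $K_h(\xi,0)=0$, that is,
$$F'(\xi\otimes\xi)=0,\qquad M'\xi=0.$$
Thus $F'=0$. The upper blocks of the commutation relation now read
$$SM'=S'M,\qquad ES'=S'E^T.\tag{1}$$
The first gives $S'M(\xi)\xi=0$.

The vectors $M(\xi)\xi$ lie in $\nu^\perp$. They span it, because $\xi\cdot M(\xi)\xi>0$ for $\xi\ne0$. Hence $S'=\delta\nu\nu^T$ for some scalar $\delta$. The second equation in (1) becomes $\delta(\xi\nu^T-\nu\xi^T)=0$. So $S'=0$, and then $M'=0$.

We now have $G'(\xi\odot u,\xi\odot u)=0$ for all tangential $\xi,u$. By polarization, $G'_{ijkl}$ is antisymmetric in $i,k$. It is also symmetric in $i,j$, and a tensor with both properties is zero. ∎

### 2.3. From invariance to commutation

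Irreducibility of characteristic varieties was used in inverse elasticity in [HILV]. Here we need irreducibility of a curve of *pairs* of roots. We use Bertini's theorem in the following form [L, Theorem 3.3.1]: under a dominant morphism from an irreducible complex variety to $\mathbb P^2$, the preimage of a general line is irreducible.

Assume that $P=\det\Gamma_C$ has no repeated factor. For almost every real three-dimensional subspace $V\subset\mathbb R^n$, the restriction $P|_V$ has no repeated factor either. Fix such a $V$.

**Lemma 8.** For almost every unit vector $\nu\in V$, every $h\in\mathcal K$ satisfies $[N(\xi),K_h(\xi)]=0$ for all $\xi\in V\cap\nu^\perp$.

*Proof.* Let $P_i$ be the irreducible complex factors of $P|_V$, and let $X_i\subset\mathbb P(V_{\mathbb C})$ be the corresponding curves. They have no real points. Every complex projective line in the plane has a real point, so $\deg X_i\ge2$.

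It follows that, for all $i,j$ including $i=j$, the map
$$(X_i\times X_j)\setminus\text{diagonal}\longrightarrow\mathbb P(V_{\mathbb C})^*$$
sending two points to the line through them is dominant. Lines in the dual plane are pencils through points of $\mathbb P(V_{\mathbb C})$. By Bertini's theorem, for $[\nu]$ outside a proper algebraic subset, each set
$$Y_{ij}=\{([\xi+\tau\nu],[\xi+\sigma\nu])\in X_i\times X_j:\ \tau\ne\sigma\}$$
is an irreducible curve. This covers almost every real $\nu$. Fix one, and take $\xi$ in the complexification of $\Pi=V\cap\nu^\perp$. Points of $Y_{ij}$ then have homogeneous coordinates $[\xi:\tau:\sigma]$.

The number of roots of $P_i(\xi+\tau\nu)$ in the upper half-plane is constant on the connected set $\Pi\setminus0$. Replacing $\xi$ by $-\xi$ negates the roots. Hence every $P_i$ has both upper and lower roots. Also, all $2n$ roots of $P(\xi+\tau\nu)$ are simple except for finitely many directions $\xi$.

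The matrix $N$ is symmetric for the nondegenerate bilinear form
$$\langle(u,s),(u',s')\rangle=u\cdot s'+s\cdot u'.$$
Eigenvectors with distinct eigenvalues are therefore orthogonal. At a simple root $\tau$, the columns of
$$r(\xi,\tau)=\binom{I}{R+\tau T}\operatorname{adj}\Gamma_C(\xi+\tau\nu)$$
span the eigenline. Consider the homogeneous polynomial matrix
$$\Psi(\xi,\tau,\sigma)=r(\xi,\sigma)^T\begin{pmatrix}0&I\\I&0\end{pmatrix}K_h(\xi)\,r(\xi,\tau).$$

Because $K_h$ preserves $\mathcal E_+$, the matrix $\Psi$ vanishes whenever $\xi$ is real with simple roots, $\tau$ is an upper root and $\sigma$ is a lower root. This gives infinitely many points on each $Y_{ij}$. By irreducibility, $\Psi$ vanishes on every $Y_{ij}$.

For real $\xi$ with simple roots, all off-diagonal entries of $K_h$ in the orthogonal eigenbasis of $N$ therefore vanish. So $[N,K_h]=0$ for these $\xi$, and for all $\xi\in\Pi$ by continuity. ∎

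*Proof of Theorem 1.* The conclusion of Lemma 8 is a semialgebraic, hence measurable, condition on the flag $(\nu,V)$. By Fubini's theorem, for almost every $\nu$ it holds for almost every $V\ni\nu$. By continuity, every $h\in\mathcal K$ then satisfies the hypothesis of Lemma 7. Thus $\Delta(C,\cdot)\not\equiv0$, which proves (a).

For (b), take $c>n-1$ and the cubic tensor
$$C(\varepsilon,\varepsilon)=c\sum_i\varepsilon_{ii}^2+\sum_{i<j}(4\varepsilon_{ij}^2-2\varepsilon_{ii}\varepsilon_{jj}).$$
It is positive definite, and
$$\Gamma_C(\zeta)=\operatorname{diag}\big(|\zeta|^2+(c-1)\zeta_i^2\big)_{i=1}^n .$$
The determinant is a product of distinct irreducible quadrics. By (a), some rotation of $C$ is rigid for the given $\nu$. Hence $\Delta(\cdot,\nu)\not\equiv0$ on the connected set $\mathcal C$. ∎

## 3. Uniqueness

### 3.1. Proof of Theorem 2

We use the Riccati equation in its layer-stripping form [NU2]. Introduce coordinates $x=y+t\nu(y)$ with $y\in\partial\Omega$, and write $dx=J\,dS(y)\,dt$. Keep the Cartesian components of $u$. In the collar, the energy form is
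$$\int\big[(\mathcal Tu_t+\mathcal Ru,\,v_t)+(\mathcal R^*u_t+\mathcal Qu,\,v)\big]\,dt,$$
with inner products in $L^2(\partial\Omega)$. Here $\mathcal T=J\Gamma_C(\nu)$, and $\mathcal R,\mathcal Q$ are tangential differential operators of orders one and two. Their coefficients involve no $t$-derivatives of $C$.

Let $\Lambda(t)$ be the DN map of $\Omega_t=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>t\}$, taken with respect to $dS(y)$. By the calculus of elliptic boundary problems [G], $\Lambda(t)$ is a smooth family of classical pseudodifferential operators of order one. Its principal symbol is
$$J\,Z_{C(y,t),\nu(y)}(\Theta\xi),\tag{2}$$
where $\Theta(y,t)$ is an invertible linear map depending only on the geometry. At $t=0$ we have $J=1$ and $\Theta=I$.

Every solution satisfies
$$\mathcal Tu_t+\mathcal Ru=-\Lambda u,\qquad (\Lambda u)_t+\mathcal R^*u_t+\mathcal Qu=0.$$
The boundary value on $\partial\Omega_t$ is arbitrary, so eliminating $u_t$ gives
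$$\partial_t\Lambda=(\Lambda+\mathcal R^*)\mathcal T^{-1}(\Lambda+\mathcal R)-\mathcal Q.\tag{3}$$

Choose a boundary neighbourhood $W$ of $x_0$ on which $(C_1,\nu)$ is rigid and the full symbols agree. By (2), $C_1=C_2$ on $W$.

Suppose that $k\ge1$ and $\partial_t^jC_1=\partial_t^jC_2$ on $W$ for all $j<k$. Differentiating (3) repeatedly expresses $\partial_t^k\Lambda(0)$ as a noncommutative polynomial in $\Lambda(0)$ and the $t$-derivatives of $\mathcal T^{-1},\mathcal R,\mathcal R^*,\mathcal Q$ of order less than $k$. Hence $\partial_t^k(\Lambda_1-\Lambda_2)(0)$ is smoothing on $W$.

By (2) and the induction hypothesis, its symbol of order one is
$$dZ\big[\partial_t^k(C_1-C_2)\big].$$
Lemma 6 gives $\partial_t^k(C_1-C_2)=0$ on $W$, which completes the induction. ∎

### 3.2. Proof of Theorem 3

We continue from cell to cell, in the spirit of [KV, CHN]. Attach a small ball centred at $x_1$ to $\Omega$, obtaining $\widetilde\Omega$. Let $D_0=\widetilde\Omega\setminus\overline\Omega$ and $S_1=\widetilde\Omega\cap\partial\Omega\Subset\Sigma$. Extend both tensors to $D_0$ by the same constant element of $\mathcal C$.

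Let $\mathcal G_j:H^{-1}(\widetilde\Omega)\to H_0^1(\widetilde\Omega)$ be the solution operators. For $f\in C_c^\infty(D_0)$, replace $\mathcal G_1f$ inside $\Omega$ by the $C_2$-solution with the same trace. Equality of the local DN maps shows that the result is $\mathcal G_2f$. Thus $\mathcal G_1f=\mathcal G_2f$ on $D_0$.

Assume inductively that the tensors agree on
$$U=D_0\cup\bigcup_{1\le l<k}(D_l\cup S_l).$$
A homogeneous solution in $U$ that vanishes on $D_0$ vanishes throughout $U$. Indeed, suppose it vanishes on the earlier side of $S_l$. Near $x_l$ it then also solves the equation whose coefficient is the analytic extension of $C|_{D_l}$. It is therefore analytic there, and so vanishes near $x_l$ and on $D_l$.

Consequently $\mathcal G_1f=\mathcal G_2f$ on $U$ for $f\in C_c^\infty(D_0)$. Symmetry of $\mathcal G_j$ and a second continuation give the same conclusion for all $f\in C_c^\infty(U)$.

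Let $\varphi\in H^{-1/2}(S_k)$ be supported near $x_k$. The distribution $\varphi\delta_{S_k}$ annihilates every $H^1_0$ function that vanishes on $U$. By Hahn–Banach, it lies in the $H^{-1}$-closure of $C_c^\infty(U)$. Therefore the two fields $\mathcal G_j(\varphi\delta_{S_k})$ agree on $U$ and have a common trace $w$ on $S_k$.

Choose small smooth domains $O^+\subset D_k$ and $O^-\subset U$ whose boundaries coincide with $S_k$ near $x_k$. Denote their DN maps by $\Lambda_j^+$ and $\Lambda^-$. The traction jump relation and local boundary regularity give
$$(\Lambda_j^++\Lambda^-)(\chi w)=\varphi\pmod{C^\infty}\quad\text{near }x_k,\qquad j=1,2,$$
where $\chi$ is a fixed cutoff equal to one near $x_k$.

These two operators are elliptic, since impedance tensors are positive definite. Their parametrices agree modulo $C^\infty$ on all such $\varphi$, so their symbols agree near $x_k$. Theorem 2, applied in $O^+$, and analyticity give $C_1=C_2$ on $D_k$. ∎

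### 3.3. Proof of Theorem 4

Let $\mathcal P_0$ be the static Poisson operator and $L_D$ the Dirichlet realization of $L_C$. Put $\mathcal P_{k+1}=-L_D^{-1}\rho\mathcal P_k$. By Green's formula, $\mathcal P_0^*$ is minus the traction of $L_D^{-1}$. Elliptic regularity and duality therefore give
$$\|\mathcal P_mf\|_{L^2(\Omega)}\le c_m\|f\|_{H^{-2m-1/2}(\partial\Omega)}.$$

Let $u$ be the dynamic solution with boundary value $\chi(\tau)f$, where $f\in C_c^\infty(\Sigma)$ and $\chi\in C_c^\infty(0,\tau_0)$. For $m\ge1$, the difference
$$v=u-\sum_{k=0}^m\chi^{(2k)}\mathcal P_kf$$
has zero initial and boundary data, and its source is $-\chi^{(2m+2)}\rho\mathcal P_mf$. Energy estimates for $v$ and $\partial_\tau v$, followed by elliptic regularity, yield
$$\|v(\tau)\|_{H^2}\le c_{m,\chi}\|f\|_{H^{-2m-1/2}}.$$

Evaluate the traction at $\tau_0/2$. Do this first with $\chi=1$ near that time, and then with $\chi=(\tau-\tau_0/2)^2/2$ near that time. Since $m$ is arbitrary, the dynamic data determine the full symbols on $\Sigma$ of
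$$\Lambda_C\qquad\text{and}\qquad\mathcal M=\mathcal P_0^*\rho\mathcal P_0 .$$
Theorem 2 now shows that $C_1-C_2$ vanishes to infinite order on a boundary neighbourhood $W$ of $x_0$.

Define $\mathcal M(t)$ in the same way in $\Omega_t$. By the Poisson operator calculus [G], this is a smooth family of classical operators of order $-1$. Its principal symbol is $\rho\,m_0$, where $m_0$ is $J$ times the $L^2(0,\infty)$ Gram matrix of the decaying half-space solutions. In particular, $m_0$ is positive definite and independent of $\rho$.

The operator $\mathcal M(t)$ is the derivative at $z=0$ of the DN map of $L_C+z\rho$. Replacing $\mathcal Q$ by $\mathcal Q+zJ\rho$ in (3) and differentiating gives
$$\partial_t\mathcal M=\mathcal M\mathcal T^{-1}(\Lambda+\mathcal R)+(\Lambda+\mathcal R^*)\mathcal T^{-1}\mathcal M-J\rho .$$
Let $k\ge0$, and suppose the normal derivatives of the densities of order less than $k$ agree on $W$. As before, $\partial_t^k(\mathcal M_1-\mathcal M_2)(0)$ is smoothing on $W$. Its symbol of order $-1$ is $\partial_t^k(\rho_1-\rho_2)\,m_0$, so the $k$-th derivatives agree too. Induction and analytic continuation finish the proof. ∎

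## 4. Counterexamples: proof of Theorem 5

The notation in this section is independent of Sections 2 and 3. Write $x=r\omega$ with $|\omega|=1$. A dot denotes $r\,d/dr$.

### 4.1. Radial tensors

Split a strain $\varepsilon$ into its radial entry $\varepsilon_{rr}$, the tangential part $\varepsilon_{r\top}$ of $\varepsilon\omega$, and its tangential block. Let $\vartheta$ and $\varepsilon^\circ$ be the trace and the trace-free part of that block. Consider
$$C(\varepsilon,\varepsilon)=\frac{(\varepsilon_{rr}+f\vartheta)^2}{\alpha}+\gamma\vartheta^2+\frac4\beta|\varepsilon_{r\top}|^2+2\eta|\varepsilon^\circ|^2,\tag{4}$$
with coefficients depending on $r$. This form is positive definite when $\alpha,\beta,\gamma,\eta>0$.

After scaling, the given isotropic tensor $C_*$ has Lamé moduli $\mu=1$ and $\lambda>-2/3$. It corresponds to
$$\alpha=\frac1{\lambda+2},\qquad f=\frac\lambda{\lambda+2},\qquad\gamma=\frac{3\lambda+2}{\lambda+2},\qquad\beta=\eta=1.\tag{5}$$

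Let $Y$ belong to a real orthonormal basis of spherical harmonics and have degree $\ell$. Put $\kappa=\ell(\ell+1)$, and consider the mode
$$u=U(r)Y\omega+V(r)\nabla_{S^2}Y+W(r)\,\omega\times\nabla_{S^2}Y .$$
For $\ell=0$ only $U$ is present. These modes are complete, and different $Y$ are orthogonal for the energy. With $\theta=2U-\kappa V$, the energy of $u$ is $\int_0^1\mathscr E\,dr$, where
$$\mathscr E=\frac{(\dot U+f\theta)^2}\alpha+\gamma\theta^2+\frac\kappa\beta\big[(\dot V-V+U)^2+(\dot W-W)^2\big]+\eta\kappa(\kappa-2)(V^2+W^2).$$

Let $\Phi=aU^2+2\kappa bUV+\kappa cV^2+\kappa hW^2$, and suppose its coefficients solve the Riccati system
$$\begin{aligned}
\dot a+a&=4\gamma+4fa+2\kappa b-\alpha a^2-\beta\kappa b^2,\\
\dot b+2b&=-2\gamma+2fb-(f+\alpha b)a+(1-\beta b)c,\\
\dot c+3c&=\eta(\kappa-2)-\beta c^2+\kappa(\gamma-2fb-\alpha b^2),\\
\dot h+3h&=\eta(\kappa-2)-\beta h^2 .
\end{aligned}\tag{6}$$
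Expanding the squares verifies the identity
$$\begin{aligned}
\mathscr E=\frac d{dr}(r\Phi)&+\frac1\alpha\big(\dot U+f\theta-\alpha(aU+\kappa bV)\big)^2\\
&+\frac\kappa\beta\big(\dot V-V+U-\beta(bU+cV)\big)^2+\frac\kappa\beta\big(\dot W-W-\beta hW\big)^2 .
\end{aligned}\tag{7}$$

### 4.2. Reduction to seven equations

We solve (6) for all $\ell$ at once while leaving $\beta(r)$ free. Take seven functions $y=(A,a_0,B,g,w,p,z)$ of $r$, independent of $\ell$. Put
$$k=\frac g{\ell-p},\qquad e=-z(\ell+2),\qquad\bar a=A\ell+a_0,\qquad q=\bar a-wB,$$
and make the ansatz
$$a=\bar a+w^2k,\qquad b=B+wk,\qquad c=e+\kappa k,\qquad h=z(\ell-1).\tag{8}$$
Define the remaining material coefficients by
$$\begin{aligned}
\alpha&=\frac{2B-\beta B^2}{A^2},& f&=\frac{(g-z)(1-\beta B)}A-\alpha B,\\
\gamma&=2fB+\alpha B^2+\beta g(g-2z),\quad&\eta&=\beta z^2 .
\end{aligned}\tag{9}$$

**Lemma 9.** There is a rational map $\mathcal F(y,\beta)$, regular where $Ag\ne0$, with the following property. If $\dot y=\mathcal F(y,\beta)$ and $p<0$, then (8) and (9) solve (6) for every $\ell\ge0$.

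*Proof.* Impose
$$\dot z=3\beta z^2-3z.$$
Since $\kappa-2=(\ell-1)(\ell+2)$, both $h$ and $e$ then solve the last equation of (6). The third equation follows from
$$\dot k+3k=\gamma-2fb-\alpha b^2-2\beta ek-\beta\kappa k^2.\tag{10}$$

Subtract $w$ times (10) from the second equation of (6). The result is
$$\begin{aligned}\dot B+2B+(\dot w-w)k={}&-(2+w)\gamma+2f(1+w)b-fa\\&-\alpha bq+(1-\beta B)c+\beta wek.\end{aligned}\tag{11}$$

Next take the first equation of (6), subtract $2w$ times the second, and add $w^2$ times (10). The result is
$$\begin{aligned}\dot{\bar a}+\bar a-2w(\dot B+2B)={}&\gamma(2+w)^2+2f(2+w)q-\alpha q^2\\&+(2B-\beta B^2)\kappa-2(1-\beta B)we.\end{aligned}\tag{12}$$

It suffices to solve (10)–(12) as identities between rational functions of $\ell$.

By the choice of $\gamma$, the right side of (10) vanishes at $\ell=\infty$. It is therefore a combination of $(\ell-p)^{-1}$ and $(\ell-p)^{-2}$. Since
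$$\dot k=\frac{\dot g}{\ell-p}+\frac{g\dot p}{(\ell-p)^2},$$
equation (10) amounts to prescribing $\dot g$ and $\dot p$.

By the choice of $f$, the right side of (11) is bounded at infinity. It has at most a simple pole, at $p$. So (11) amounts to prescribing $\dot B$ and $\dot w$.

By the choice of $\alpha$, the right side of (12) is a polynomial of degree at most one. So (12) amounts to prescribing $\dot A$ and $\dot a_0$.

Only divisions by $A$ and $g$ occur. ∎

The isotropic medium is an equilibrium of this system. Define $y_*$ by
$$p=-\frac1{\lambda+3}\in(-\tfrac37,0),\qquad A=2(1+p),\qquad a_0=1+7p+2p^2,$$
$$B=-2p,\qquad g=3+2p,\qquad w=-(1+p),\qquad z=1 .$$
For $\beta=1$, formula (9) gives
$$\alpha=-\frac p{1+p},\qquad f=\frac{1+3p}{1+p},\qquad\gamma=\frac{3+7p}{1+p},\qquad\eta=1,$$
which is (5). At this point,
$$f+\alpha B=1-B=1+2p,\qquad\alpha w^2=-p(1+p),\qquad q=2(1+p)\ell+1+5p.$$
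Substitution shows that the right sides of (10), (11) and (12) are $3k$, $2B-wk$ and $\bar a-4wB$, respectively. Hence $\mathcal F(y_*,1)=0$.

**Lemma 10.** Let $(y,\beta)$ solve $\dot y=\mathcal F(y,\beta)$ on $(0,1]$. Suppose it is uniformly close to $(y_*,1)$ and equals $(y_*,1)+O(r^2)$ as $r\to0$. Suppose also that the tensor given by (4) and (9) is smooth on the closed ball. Then its DN map depends only on $y(1)\in\mathbb R^7$.

*Proof.* The tensor is positive definite because it is close to $C_*$. Fix a mode and its boundary values. The energy minimizer is smooth, so $r\Phi\to0$ at the origin. By (7), its energy is at least $\Phi|_{r=1}$.

To attain this value, set the three squares in (7) equal to zero and solve inward from $r=1$. This is a linear system for $(\dot U,\dot V,\dot W)$ with matrix $M_\ell+O(r^2)$, where $M_\ell$ is its value at $(y_*,1)$.

The $(U,V)$ block of $M_\ell$ has trace $2\ell$, and has the eigenvector $(\ell,1)$ with eigenvalue $\ell-1$. The $W$ entry is $\ell$. For $\ell\ge1$, the eigenvalues are thus the distinct nonnegative numbers $\ell-1,\ell,\ell+1$. For $\ell=0$, the single equation for $U$ has exponent $1$.

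Gronwall's inequality in the variable $\log r$ shows that the solution and its dotted derivative stay bounded as $r\to0$. The displacement is then bounded with gradient $O(1/r)$, so it belongs to $H^1$ of the ball. By (7), its energy is $\Phi|_{r=1}$.

Thus the quadratic form of the DN map on each mode is $\Phi|_{r=1}$. By (8), this depends only on $y(1)$. ∎

### 4.3. Analytic families

Put $s=r^2$ and $\mathcal L=\partial_y\mathcal F(y_*,1)$. Choose an integer $m\ge2$ with $2m>\|\mathcal L\|$. Let $\mathcal B$ be the Banach algebra of real power series
$$\sum_{j\ge m}c_js^j\qquad\text{with}\qquad\sum_{j\ge m}|c_j|2^j<\infty .$$
The operator $(2s\partial_s-\mathcal L)^{-1}$ acts on the $j$-th coefficient by $(2j-\mathcal L)^{-1}$, so it is bounded on $\mathcal B^7$.

For $\beta=1+\psi$ and $y=y_*+v$, the differential equation becomes
$$v=(2s\partial_s-\mathcal L)^{-1}\big[\mathcal F(y_*+v,1+\psi)-\mathcal Lv\big].$$
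The right side is analytic near $(0,0)\in\mathcal B^7\times\mathcal B$. It vanishes at that point, and so does its $v$-derivative. The implicit function theorem gives a small solution $v(\psi)$, depending analytically on small $\psi\in\mathcal B$.

The resulting tensor $C_\psi$ is analytic also at the origin. Indeed, by (4), $C_\psi-C_*$ is a finite sum of elements of $\mathcal B$, evaluated at $|x|^2$, times even polynomials in $\omega$ of degree at most four. Those elements are divisible by $|x|^4$. Hence $C_\psi$ is analytic for $|x|<\sqrt2$, and it tends to $C_*$ in $C^\infty$ of the closed unit ball as $\psi\to0$. Different $\psi$ give different tensors, since (4) determines $\beta$.

Restrict $\psi$ to an arbitrarily small ball in a $(d+7)$-dimensional subspace of $\mathcal B$. Apply the constant rank theorem to $\psi\mapsto y(1)\in\mathbb R^7$ at a point where its rank is maximal. Some level set contains a manifold of dimension at least $d$. By Lemma 10, all the corresponding tensors have the same DN map. This proves (a).

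### 4.4. Smooth families in any domain

Now take $\beta=1+\psi(r)$, with $\psi$ small in a $(d+7)$-dimensional subspace of $C_c^\infty((\frac14,\frac12))$. Solve $\dot y=\mathcal F(y,\beta)$ with $y=y_*$ for $r\le\frac14$. The same rank argument gives a $d$-parameter family with a common value $y(1)$, and hence a common DN map on the ball.

By uniqueness for the differential equation, these tensors agree for $\frac12\le r\le1$. Translate and rescale the ball so that its closure lies in $\Omega$. Since $\mathcal C$ is convex, we can extend all the tensors by one smooth $\mathcal C$-valued field equal to the prescribed field near $\partial\Omega$.

Minimizing the energy first inside the ball and then outside it shows that the DN maps on $\partial\Omega$ coincide. This proves (b). ∎
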